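# Sampling colorings in $O(\log n)$ rounds with $5\Delta/4$ colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng, Sun and Yin showed that a network of maximum degree $\Delta$ can sample an almost uniform proper $q$-coloring in $O(\log n)$ rounds, with a constant independent of $\Delta$, when $q\ge(2+\sqrt2+\delta)\Delta$. This was later improved to $q\ge(2+\delta)\Delta$. For all large $\Delta$, we obtain the same round complexity when $q\ge5\Delta/4$ on arbitrary graphs, and when $q\ge(1+\delta)\Delta$ on triangle-free graphs. In both cases Glauber dynamics mixes in $O(n\log n)$ steps, uniformly in $\Delta$. Both thresholds improve on $(1+1/\mathrm e+\delta)\Delta$, the best previously known even for sequential polynomial-time sampling.

## 1. Introduction

The vertices of an $n$-vertex graph $G$ of maximum degree at most $\Delta$ communicate with their neighbors in synchronous rounds. They know the parameters of the problem, including a polynomial upper bound on $n$. They must output a coloring whose law is within total variation distance $\varepsilon$ of the uniform distribution on proper $q$-colorings.

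Feng, Sun and Yin [FSY, Theorem 1.2] solved this problem in $O(\log(n/\varepsilon))$ rounds for $q\ge(2+\sqrt2+\delta)\Delta$, where $\Delta\ge9$ may be unbounded. They also proved that $\Omega(\log n)$ rounds are necessary for every fixed $q\ge3$, already on paths.

### Previous results

*Distributed sampling.* Fischer and Ghaffari [FG] and Feng, Hayes and Yin [FHY18] lowered the threshold to $(2+\delta)\Delta$. Feng and Yin [FY] gave an $O(\log^3n)$-round sampler for triangle-free graphs above roughly $1.763\Delta$. The distributed flip dynamics of [CFV] converges quickly slightly below $11\Delta/6$, but the corrected version of that paper notes that its stationary distribution need not be uniform.

*Sequential sampling on general graphs.* The threshold went from $2\Delta$ [Jer] to $11\Delta/6$ [Vig] and then slightly lower [CDMPP]. For large $\Delta$ it was improved to $1.809\Delta$ [CV] and $1.7408\Delta$ [LO]. The record is due to Yang [Yan], who reached $(1+1/\mathrm e+\delta)\Delta\approx1.368\Delta$. There the mixing time is $O(n^2\log q)$, or $O(n\log n)$ with a constant depending on $\Delta$ and $q$.

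*Sequential sampling under girth assumptions.* For $q\ge(1+\delta)\Delta$ and large $\Delta$, Jain, Mizgerd and Vigoda [JMV] proved $O(n\log n)$ mixing at girth at least $7$. Chen and Liu [CL] proved $O(n^2\log q)$ mixing at girth at least $5$ and left the triangle-free case open.

### The new result

**Theorem 1.** For every $\delta\in(0,1]$ there are constants $s_0$ and $C$ with the following property. Let $G$ have $n$ vertices and maximum degree at most $\Delta$, let $q\ge\Delta+s_0$, and let $0<\varepsilon\le1/2$. Suppose that either

* **(a)** $q\ge\frac54\Delta$, or
* **(b)** $G$ is triangle-free and $q\ge(1+\delta)\Delta$.

Then:

1. A distributed algorithm samples a uniform proper $q$-coloring within total variation distance $\varepsilon$ in $C\log(n/\varepsilon)$ rounds, using messages of $O(\log(nq/\varepsilon))$ bits.
2. The heat-bath Glauber dynamics has $\varepsilon$-mixing time at most $Cn\log(n/\varepsilon)$.

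In case (a) the constants are absolute.

The condition $q\ge\Delta+s_0$ is automatic for large $\Delta$. The constants are large and are not optimized. The order $\log n$ is optimal by [FSY]. The ratio $1$ in (b) is the natural limit, since approximate counting on triangle-free graphs is NP-hard for even $q$ with $4\le q<\Delta$ [GŠV].

### Method and credit

The proof has three main parts.

First, a spectral gap under all pinnings implies approximate tensorization of entropy, with a constant independent of $\Delta$ and $q$ (Section 3). The constant in the general theorem of Chen, Liu and Vigoda [CLV] grows with both.

Second, we reduce the spectral gap for colorings to that of hard-core models whose activities are the reciprocals of the *expected* numbers of available colors (Section 6). The hidden hard-core models, and the separation of a gradient into a mean part and a fluctuating part, are due to Yang [Yan], who uses worst-case numbers of available colors. We replace Yang's resolvent argument by a linear correction, which allows atypical vertices to be frozen. The entropy theorem, applied inductively, shows that those vertices are negligible.

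Third, a sparse neighborhood leaves many colors available, while a dense neighborhood raises the hard-core threshold. Sections 4 and 5 balance these effects.

Other borrowed ideas are credited where they are used. Standard facts about entropy and Markov chains can be found in [BLM, LP].

## 2. List-coloring instances

Let $s\ge16$ be an integer and let $K\ge2$. An **$(s,K)$-instance** is a finite simple graph $G=(V,E)$, with degrees $d_v$ and color lists $L_v$, such that
$$d_v+s\le|L_v|\le Ks\qquad(v\in V).$$
Let $\mu$ be the uniform distribution on its proper list colorings. Put
$$A_v(\sigma)=L_v\setminus\sigma(N(v)),\qquad \ell_v(\sigma)=|A_v(\sigma)|\in[s,Ks].$$
Given all other colors, $\sigma_v$ is uniform on $A_v$. We write $P_v$, $\operatorname{Var}_v$ and $\operatorname{Ent}_v$ for expectation, variance and entropy under this conditional law. Here $\operatorname{Ent}f=\mathbb Ef\log f-\mathbb Ef\log\mathbb Ef$. Double sums over $u\sim v$ or $u\ne v$ run over ordered pairs, and $N[v]=N(v)\cup\{v\}$.

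To *pin* a proper partial coloring means to delete its vertices and remove their colors from their neighbors' lists. This is the same as conditioning $\mu$. Pinning and vertex deletion both preserve the class of $(s,K)$-instances.

If at most two colors are forbidden at each of at most $2Ks$ vertices, then successive conditioning gives
$$\mu(\text{no forbidden color is used})\ge(1-2/s)^{2Ks}\ge\mathrm e^{-5K}.\tag{1}$$
Hence, with $M=K\mathrm e^{5K}$, the marginals satisfy
$$\frac1{Ms}\le\mu_v(c)\le\frac1s\qquad(c\in L_v).\tag{2}$$

An instance **has gap $\gamma$** if $\gamma\operatorname{Var}f\le\sum_v\mathbb E\operatorname{Var}_vf$ for all $f$. It **satisfies $\mathrm{AT}(C)$** if $\operatorname{Ent}f\le C\sum_v\mathbb E\operatorname{Ent}_vf$ for all $f\ge0$.

**Theorem 2.** If an $(s,K)$-instance and all its pinnings have gap $\gamma\in(0,1]$, then it satisfies $\mathrm{AT}(\mathrm e^{C_K/\gamma})$, where $C_K$ depends only on $K$.

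**Theorem 3.** For every $K\ge2$ there are $s_0$ and $\gamma>0$ such that every triangle-free $(s,K)$-instance with $s\ge s_0$ has gap $\gamma$. For $K=5$ this holds without the assumption that the graph is triangle-free.

## 3. From spectral gap to entropy

In this section $\lesssim$ hides factors depending only on $K$. Let $\phi(p,m)=p\log(p/m)-p+m$, so that relative entropy is $D(p\|m)=\sum_c\phi(p(c),m(c))$. We use
$$\phi(p,m)\ge\frac{(p-m)^2}{2\max(p,m)},\qquad \phi(p,m)\ge p\Big(\log\frac pm-1\Big).\tag{3}$$

Let $p\ll m$ be two laws of a pair $(\sigma_u,\sigma_v)$. Put $k_u=D(p_u\|m_u)$ and $g_u=p_u/m_u-1$, viewed as a function of $\sigma_u$, and similarly for $v$. The variational formula for relative entropy and $\log(1+x)\le x$ give
$$k_u+k_v=\mathbb E_p\log\big[(1+g_u)(1+g_v)\big]\le D(p\|m)+\mathbb E_m[g_ug_v].\tag{4}$$

### 3.1 One edge

**Lemma 4.** Let $u\sim v$ in an $(s,K)$-instance, and let $m$ be the marginal of $\mu$ on $\{u,v\}$. For every $p\ll m$, writing $D=D(p\|m)$,
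$$D\lesssim(D-k_u)+(D-k_v).$$

*Proof.* The claim is that the two-site measure $m$ satisfies $\mathrm{AT}(O_K(1))$. Let $\pi$ be uniform on $\{(a,c)\in L_u\times L_v:a\ne c\}$. By (1) applied to $G-u-v$, we have $\mathrm e^{-5K}\le m/\pi\le\mathrm e^{5K}$. The formula $\operatorname{Ent}f=\inf_{t>0}\mathbb E\phi(f,t)$ and its conditional version show that replacing $m$ by $\pi$ changes both sides of AT by bounded factors (the Holley–Stroock argument). So assume $m=\pi$.

Both lists have at least $17$ colors, so $\pi\le(17/16)^2\,\pi_u\otimes\pi_v\le\frac76\,\pi_u\otimes\pi_v$. Thus $\omega=7\,\pi_u\otimes\pi_v-6\pi$ is a probability measure with marginals $\pi_u,\pi_v$.

For $x,y\ge-1$ we have $-xy\le2\phi(1+x,1)+2\phi(1+y,1)$. It suffices to check this for $x\ge0\ge y$. In that case Young's inequality gives $x|y|\le\phi(1+x,1)+\mathrm e^{|y|}-1-|y|$, and $\mathrm e^{|y|}-1-|y|\le y^2\le2\phi(1+y,1)$. Therefore
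$$\mathbb E_\pi[g_ug_v]=-\tfrac16\,\mathbb E_\omega[g_ug_v]\le\tfrac13(k_u+k_v).$$
By (4), $k_u+k_v\le\frac32D$. Equivalently, $D\le2(2D-k_u-k_v)$. ∎

### 3.2 A covariance bound

For a probability vector $p$, let $\hat p(c)=p(c)\mathbf 1[p(c)>16/s]$ be its *heavy part*.

**Lemma 5.** Suppose an $(s,K)$-instance has gap $\gamma\le1$. For each $v$, let $p_v$ be any distribution on $L_v$, and put $k_v=D(p_v\|\mu_v)$ and $g_v=p_v/\mu_v-1$. Then
$$\sum_{u\ne v}\mathbb E_\mu[g_ug_v]\lesssim\frac1{\gamma s}\Big[\sum_vd_vk_v+\sum_u\sum_{c\in L_u}\Big(\sum_{v\in N(u)}\hat p_v(c)\Big)^2\Big].$$

*Proof.* Let $x_v=p_v-\mu_v$ and $z_v=|x_v|\mathbf 1[p_v\le16/s]$, extended by zero outside $L_v$. By (2), (3) and Pinsker's inequality,
$$|x_v|\le z_v+\hat p_v,\quad z_v\le\frac{16}s,\quad\|z_v\|_2^2\le\frac{32k_v}s,\quad\|\hat p_v\|_1\le k_v,\quad\|x_v\|_1^2\le2k_v.\tag{5}$$

Let $G_v=P_vg_v$ be the average of $g_v$ over $A_v$. For $u\sim v$, let $G_v^u$ be its average over $L_v\setminus\sigma(N(v)\setminus\{u\})$. This does not depend on $\sigma_u$. If the two averaging sets differ, then
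$$G_v-G_v^u=\frac{G_v^u-g_v(\sigma_u)}{\ell_v}.$$
By (2), $|g_v|\le Ms|x_v|$, so $|G_v^u|\le M\|x_v\|_1\le2M$. Also $g_v\ge-1$. Hence $R_u:=\sum_{v\in N(u)}(G_v-G_v^u)$ satisfies
$$R_u\le\frac{3Md_u}s,\qquad|R_u|\le M\big(\alpha_u(\sigma_u)+\beta_u(\sigma_u)\big),\tag{6}$$
where the vectors $\alpha_u,\beta_u$ on $L_u$ are
$$\alpha_u(c)=\sum_{v\in N(u)}\Big(z_v(c)+\frac{\|x_v\|_1}s\Big),\qquad\beta_u(c)=\sum_{v\in N(u)}\hat p_v(c).$$
By (5), $\|\alpha_u\|_2\lesssim\sum_{v\in N(u)}\sqrt{k_v/s}$. Since $\mu_u\le1/s$ and $d_u\le Ks$,
$$\mathbb ER_u^2\lesssim\frac1s\Big(\sum_{v\in N(u)}k_v+\|\beta_u\|_2^2\Big).\tag{7}$$

Next write $\mathbb E[g_uR_u]=\sum_cx_u(c)\,\mathbb E[R_u\mid\sigma_u=c]$. On heavy colors, $0<x_u(c)\le\hat p_u(c)$, and we use the first bound in (6). On the other colors we use the second. This gives
$$\mathbb E[g_uR_u]\lesssim\frac{d_uk_u}s+\|z_u\|_2\|\alpha_u\|_2+\frac{\|\beta_u\|_1}s\lesssim\frac1s\sum_{v\in N(u)}(k_u+k_v).\tag{8}$$

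Finally let $F=\sum_vG_v$, which has mean zero. Neither $F-R_u$ nor $G_u$ depends on $\sigma_u$. In particular, both are orthogonal to $g_u-G_u$. Using $\mathbb E[g_ug_v]=\mathbb E[g_uG_v]$ for $u\ne v$, we get
$$\sum_{u\ne v}\mathbb E[g_ug_v]=\operatorname{Var}F+\sum_u\mathbb E\big[g_uR_u-G_uR_u-G_u^2\big].$$
The gap gives $\operatorname{Var}F\le\gamma^{-1}\sum_u\mathbb ER_u^2$. Also $-G_uR_u-G_u^2\le R_u^2/4$. Now apply (7) and (8). ∎

### 3.3 Proof of Theorem 2

The heavy term in Lemma 5 can be much larger than the entropy. It cannot remain large as vertices are revealed, because a color that is likely on the neighbors of $u$ soon leaves the list of $u$.

Normalize $\mathbb E_\mu f=1$ and let $X$ have law $f\mu$. For $v\notin S$, let $p_v^S$ be the conditional law of $X_v$ given $X_S$, and put
$$k_v(S)=\mathbb E\,D\big(p_v^S\,\big\|\,\mu_v(\cdot\mid X_S)\big).$$
For distinct $u,v\notin S$, the chain rule identifies $k_u(S)+k_v(S+u)$ with the expected relative entropy of the pair $(X_u,X_v)$ given $X_S$. So Lemma 4, applied to pinned instances, gives
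$$k_v(S)\lesssim k_v(S+u)+k_u(S+v)\qquad(u\sim v,\ u,v\notin S).\tag{9}$$

Take independent uniform times $T_v\in[0,1]$, independent of $X$. Set
$$S_t=\{v:T_v<t\},\qquad h_v(t)=\mathbb E\,k_v(S_t-v),\qquad h=\sum_vh_v.$$
The function $h$ is a polynomial. By the chain rule,
$$\operatorname{Ent}f=\int_0^1h(t)\,dt,\qquad h(1)=\sum_v\mathbb E\operatorname{Ent}_vf.\tag{10}$$
For $t<1$, differentiation gives
$$-h'(t)=\frac1{(1-t)^2}\,\mathbb E\sum_{u\ne v;\ u,v\notin S_t}\big(k_v(S_t)-k_v(S_t+u)\big).$$

For $u\notin S$, define
$$b_u(S,c)=\mathbf 1\big[c\in L_u\setminus X(N(u)\cap S)\big]\sum_{v\in N(u)\setminus S}\hat p_v^S(c).$$
Apply (4) and then Lemma 5 to the instance pinned at $X_{S_t}$. We obtain
$$-h'(t)\lesssim\gamma^{-1}\big(a(t)+j(t)\big),\tag{11}$$
where
$$a(t)=\frac1s\sum_{u\sim v}\mathbb E\,k_v(S_t-u-v),\qquad j(t)=\frac1{s(1-t)^2}\,\mathbb E\sum_{u\notin S_t}\sum_cb_u(S_t,c)^2.$$

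*The term $a$.* With $S=S_t-u-v$, we have $h_v(t)=\mathbb E[(1-t)k_v(S)+t\,k_v(S+u)]$. Write $k_v(S)=(1-t)k_v(S)+t\,k_v(S)$ and apply (9) to the second summand. This gives
$$\mathbb E\,k_v(S_t-u-v)\lesssim h_u(t)+h_v(t)\qquad(u\sim v,\ 0\le t\le1).\tag{12}$$
Degrees are at most $Ks$, so $a(t)\lesssim h(t)$.

*The term $j$.* The vector $b_u(S,\cdot)$ is determined by $X_S$, and $b_u(S,c)\le\sum_{w\in N(u)\setminus S}\Pr(X_w=c\mid X_S)$. Bounding one factor of the square in this way gives
$$j(t)\le\frac1s\sum_{u\sim w}\mathbb E\,b_u(S_t-u-w,X_w).$$
The time $T_w$ is uniform and independent of everything in the summand. Hence
$$\int_0^1j(t)\,dt\le\frac1s\sum_u\mathbb E\sum_{w\in N(u)}b_u(S_{T_w}-u,X_w).$$
The term of $w$ vanishes unless $w$ is the earliest neighbor of $u$ with color $X_w$. Each color therefore contributes at most once, and
$$\int_0^1j(t)\,dt\le\frac1s\sum_{u\sim v}\sum_c\mathbb E\max_t\hat p_v^{\,S_t-u-v}(c).\tag{13}$$

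Fix $u,v,c$ and the times. Then $p_v^{S_t-u-v}(c)$ is a nonnegative martingale with finitely many steps. Let $Y^*$ be its maximum and $Y=p_v^{V-u-v}(c)$ its final value. Doob's inequality $x\Pr(Y^*>x)\le\mathbb E[Y;Y^*>x]$ implies $x\Pr(Y^*>x)\le2\mathbb E[Y;Y>x/2]$. With $\tau=16/s$, it follows that
$$\mathbb E[Y^*;Y^*>\tau]=\tau\Pr(Y^*>\tau)+\int_\tau^\infty\Pr(Y^*>x)\,dx\le2\,\mathbb E\Big[Y\Big(1+\log\frac{sY}8\Big);Y>\frac8s\Big].$$
By (2), (3) and $\log8>2$, the right side is at most $2\mathbb E\,\phi(Y,\mu_v(c\mid X_{V-u-v}))$. Summing over $c$ gives $2k_v(V-u-v)$. Thus (13), together with (12) at $t=1$, yields $\int_0^1j\lesssim h(1)$.

Gronwall's inequality applied to (11) now gives $h(t)\le\mathrm e^{C_K/\gamma}h(1)$ for all $t$. The theorem follows from (10). ∎

## 4. Hard-core models with dense neighborhoods

The hard-core model with activities $\lambda_v>0$ is the law $\nu(I)\propto\prod_{v\in I}\lambda_v$ on independent sets. Call $v$ *free* if $I\cap N[v]=\emptyset$. Put $\partial_vh(I)=h(I+v)-h(I)$ if $v$ is free, and $\partial_vh(I)=0$ otherwise. Let $E(B)$ be the set of edges inside $B$.

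**Lemma 6.** Let $d,\Lambda\ge1$, $\beta\in[0,3/4]$ and $\zeta\in(0,1)$. Suppose that all degrees are at most $d$, that all $\lambda_v\le\Lambda/d$, and that for every $v$ and every $B\subseteq N(v)$,
$$\lambda_v\Big(|B|-\frac\beta d|E(B)|\Big)\le(1-\zeta)\,\mathrm e\,\Big(1-\beta+\frac\beta d|B|\Big).\tag{14}$$
Then there is $\theta=\theta(\zeta,\Lambda)\in(0,1]$ such that, for all $h$,
$$\theta\operatorname{Var}_\nu h\le\sum_v\lambda_v\,\mathbb E_\nu(\partial_vh)^2.$$

The hypotheses are inherited by induced subgraphs and by smaller activities.

*Proof.* **Covariance.** We use Weitz's recursion [Wei] with a square-root potential. The weights record deleted neighbors, in the spirit of connective-constant bounds [SSŠY, MP].

Perturb each $\lambda_w$ to $\lambda_w\mathrm e^{ta_w}$, where $|a_w|\le\lambda_w^{-1/2}$. For $v\in U\subseteq V$, let $x_v^U$ be the odds that $v$ is occupied in the model on $G[U]$. Let $y_v^U$ be the derivative of $\log x_v^U$ at $t=0$, and let
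$$\omega_v^U=1-\frac\beta d|N(v)\setminus U|\in[1/4,1].$$
We prove by induction on $|U|$ that
$$\sqrt{x_v^U}\,|y_v^U|\le\frac4\zeta\sqrt{\omega_v^U}.\tag{15}$$

Write $B=N(v)\cap U=\{u_1,\dots,u_r\}$ and $U_i=U\setminus\{v,u_1,\dots,u_{i-1}\}$. Let $x_i,y_i,\omega_i$ be the quantities for $(u_i,U_i)$. Put $p_i=x_i/(1+x_i)$ and $S=\sum_ip_i$. Then
$$x_v^U=\lambda_v\prod_i(1-p_i)\le\lambda_v\mathrm e^{-S},\qquad y_v^U=a_v-\sum_ip_iy_i.$$
Each edge inside $B$ gives its later endpoint a deleted neighbor, so $\sum_i\omega_i\le|B|-\beta|E(B)|/d$. Also $\omega_v^U\ge1-\beta+\beta|B|/d$. The induction hypothesis, Cauchy–Schwarz, $S\mathrm e^{-S}\le1/\mathrm e$ and (14) give
$$\sqrt{x_v^U}\,|y_v^U|\le1+\frac4\zeta\sqrt{x_v^U}\sum_i\sqrt{p_i\omega_i}\le1+\frac4\zeta\sqrt{\lambda_vS\mathrm e^{-S}\sum_i\omega_i}\le1+\frac4\zeta\sqrt{(1-\zeta)\omega_v^U}.$$
Since $\omega_v^U\ge1/4$, this proves (15).

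Let $\mathbf 1_v=\mathbf 1[v\in I]$ and $p_v=\mathbb E\mathbf 1_v$. Differentiating $p_v$ gives
$$\sum_wa_w\operatorname{Cov}(\mathbf 1_v,\mathbf 1_w)=p_v(1-p_v)y_v^V\le\frac4\zeta\sqrt{\lambda_v}.$$
The signs of the $a_w$ are arbitrary. So the symmetric matrix with entries $\operatorname{Cov}(\mathbf 1_v,\mathbf 1_w)/\sqrt{\lambda_v\lambda_w}$ has absolute row sums at most $4/\zeta$. Moreover $p_v=\lambda_v\,\nu(v\text{ free})\ge\lambda_v\mathrm e^{-2\Lambda}$. With $C=4\mathrm e^{2\Lambda}/\zeta$, we conclude that $\operatorname{Var}(\sum_vb_v\mathbf 1_v)\le C\sum_vp_vb_v^2$ for all $b$. Taking $b_v=\operatorname{Cov}(h,\mathbf 1_v)/p_v$ and using Cauchy–Schwarz,
$$\sum_v\frac{\operatorname{Cov}(h,\mathbf 1_v)^2}{p_v}\le C\operatorname{Var}h.\tag{16}$$

**Lowering the activities.** This step is the field-dynamics argument of [CFYZ], in the continuous form of [CE]. Draw $I\sim\nu$ and reveal each of its elements at an independent uniform time in $[0,1]$. Let $J_t$ be the set revealed by time $t$, and let $\nu_t$ be the conditional law of $I$ given the history. Under $\nu_t$, the set $I\setminus J_t$ is hard-core on $G-N[J_t]$ with activities $(1-t)\lambda$.

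A vertex $v\notin N[J_t]$ is revealed at rate $\nu_t(v\in I)/(1-t)$. The martingale $\mathbb E_{\nu_t}h$ then jumps by $\operatorname{Cov}_{\nu_t}(h,\mathbf 1_v)/\nu_t(v\in I)$, and it is smooth between jumps. By the law of total variance and (16), $\Phi(t)=\mathbb E\operatorname{Var}_{\nu_t}h$ satisfies
$$-\Phi'(t)=\frac1{1-t}\,\mathbb E\sum_{v\notin N[J_t]}\frac{\operatorname{Cov}_{\nu_t}(h,\mathbf 1_v)^2}{\nu_t(v\in I)}\le\frac{C\,\Phi(t)}{1-t}.$$
Thus $\operatorname{Var}_\nu h\le(2\Lambda)^C\Phi(t_0)$ for $t_0=1-1/(2\Lambda)$.

At time $t_0$ all activities are at most $1/(2d)$. Path coupling then gives heat-bath gap at least $1/2$, so
$$\operatorname{Var}_{\nu_{t_0}}h\le2\,\mathbb E_{\nu_{t_0}}\sum_{v\in I}\big(h(I)-h(I-v)\big)^2.$$
The expectation of the right side is $2\sum_v\lambda_v\mathbb E_\nu(\partial_vh)^2$. Take $\theta=\frac12(2\Lambda)^{-C}$. ∎

We need the Bochner form of this inequality (compare [BCDP]).

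**Corollary 7.** Under the hypotheses of Lemma 6, if all $\lambda_v\le1/(s-1)$, then
$$\theta(s-1)\sum_v\mathbb E(\partial_vh)^2\le\sum_v\Big(1+\frac1{\lambda_v}\Big)\mathbb E(\partial_vh)^2+\sum_{u\sim v}\mathbb E[\partial_uh\,\partial_vh]+\sum_{u\ne v,\ u\not\sim v}\mathbb E(\partial_u\partial_vh)^2.$$

*Proof.* Let $-H_v$ be the generator that adds a free $v$ at rate $1$ and removes an occupied $v$ at rate $1/\lambda_v$. Then $\langle g,H_vh\rangle=\mathbb E[\partial_vg\,\partial_vh]$. By Lemma 6, $H=\sum_vH_v$ has spectral gap at least $\theta(s-1)$. Hence $\theta(s-1)\langle h,Hh\rangle\le\|Hh\|^2$.

Expanding $\|Hh\|^2$ gives the three sums. For the first, $H_v$ is $1+1/\lambda_v$ times an orthogonal projection. For the second, if $u\sim v$ then $H_uh\cdot H_vh$ vanishes unless both vertices are free. For the third, if $u,v$ are distinct and nonadjacent then $\partial_u$ commutes with $H_v$. ∎

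## 5. The expected number of available colors

In an $(s,K)$-instance, let $\bar\ell_v\ge s$ be the expectation of $\ell_v$ under a uniform list coloring of $G-v$. Define
$$\lambda_v^*=\frac1{\bar\ell_v-s^{3/4}-1}.$$

**Lemma 8.** Suppose that $K=5$ or that $G$ is triangle-free. If $s$ is large enough in terms of $K$, then $\lambda^*$ satisfies the hypotheses of Lemma 6 with $d=(K-1)s$, $\Lambda=2K$, and $\zeta=\min\{1/100,1/(2K)\}$.

*Proof.* Degrees are at most $d$. As $s\to\infty$ we have $\lambda_v^*\bar\ell_v=1+o(1)$ uniformly, and so $\lambda_v^*\le2/s\le\Lambda/d$. It remains to prove (14). All probabilities below refer to $G-v$.

**Triangle-free graphs.** Take $\beta=0$. We use the local uniformity calculation of Dyer and Frieze [DF]. Given the colors outside $N[v]$, the neighbors $u$ of $v$ are independent, with laws $a_u\le1/s$. By Jensen's inequality, the conditional expectation of $\ell_v$ is
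$$\sum_{c\in L_v}\prod_{u\in N(v)}(1-a_u(c))\ge\sum_{c\in L_v}\exp\Big(-\frac s{s-1}\sum_ua_u(c)\Big)\ge|L_v|\exp\Big(-\frac s{s-1}\cdot\frac{d_v}{|L_v|}\Big).$$
We have $d_v/|L_v|\le1-1/K$. So for $s\ge K$ we get $\bar\ell_v\ge|L_v|/\mathrm e$, and hence $d_v\le(1-1/K)\,\mathrm e\,\bar\ell_v$. This gives (14) for large $s$.

**General graphs with $K=5$.** Take $\beta=3/4$. Here $d=4s$. Fix $B\subseteq N(v)$, and write $r=|B|$ and $z=\bar\ell_v-s\ge0$.

Call $u\in N(v)$ *unique* if its color lies in $L_v$ and appears on no other neighbor of $v$. If $k$ neighbors are not unique, then at most $d_v-k/2$ colors of $L_v$ appear on $N(v)$, so $\ell_v\ge s+k/2$. Thus $\mathbb Ek\le2z$.

Let $a_u\le1/s$ be the conditional law of $\sigma_u$ given all other colors of $G-v$, and put $W_c=\sum_{u\in B}a_u(c)$. The colors that would make $u$ unique all lie in $A_v\cup\{\sigma_u\}$. Hence $\Pr(u\text{ is unique})\le\mathbb E\sum_{c\in A_v}a_u(c)+1/s$, and
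$$\mathbb E\sum_{c\in A_v}W_c\ge r-2z-\frac rs.$$

Distinct nonadjacent $u,w\in B$ are independent given all other colors. So $\mathbb E\sum_{c\in A_v}a_u(c)a_w(c)$ is at most the probability that $u$ and $w$ share a color that appears on no other neighbor of $v$. This event occurs for at most $k$ ordered pairs. For adjacent or equal $u,w$, we use $\sum_ca_u(c)a_w(c)\le1/s$. Therefore
$$\mathbb E\sum_{c\in A_v}W_c^2\le2z+\frac{2|E(B)|+r}s.$$

For $t\ge0$, expand $\mathbb E\sum_{c\in A_v}(W_c-t)^2\ge0$ using these two bounds and $\mathbb E|A_v|=s+z$. The result is
$$|E(B)|\ge str-\frac{s^2t^2}2-sz\Big(1+2t+\frac{t^2}2\Big)-r\Big(t+\frac12\Big).$$
Put $\rho=r/s\le4$ and choose $t=\min(\rho,8/3)$. Then
$$r-\frac3{16s}|E(B)|\le s\Big[\rho-\frac{3t\rho}{16}+\frac{3t^2}{32}\Big]+z\Big[\frac3{16}+\frac{3t}8+\frac{3t^2}{32}\Big]+3.$$

Both brackets are at most $\frac23+\frac\rho2$. For the first, equality holds when $t=8/3$, and when $t=\rho$ the difference is $\frac3{32}(\rho-\frac83)^2$. The second is convex in $t$ and is below $\frac23+\frac t2$ at $t=0$ and at $t=8/3$, where it equals $89/48$.

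Let $\omega=1-\beta+\beta r/d=\frac14+\frac{3\rho}{16}$, so that $\frac23+\frac\rho2=\frac83\omega$. We have shown
$$\lambda_v^*\Big(r-\frac\beta d|E(B)|\Big)\le\lambda_v^*\Big(\frac83\,\omega\,\bar\ell_v+3\Big)=\Big(\frac83+o(1)\Big)\omega.$$
Since $8/3<0.99\,\mathrm e$, this proves (14) for large $s$. ∎

## 6. The spectral gap: proof of Theorem 3

Fix $K$ and one of the two classes of instances in Theorem 3. The class is closed under pinning and vertex deletion. Let $\theta=\theta(K)$ be given by Lemmas 6 and 8. Put $\gamma=\theta/(2K)$, and let $C_1=\mathrm e^{C_K/\gamma}$ be the constant from Theorem 2.

These constants are fixed before $s$ is chosen. In this section $O(\cdot)$ depends only on $K$, and $o(1)$ tends to zero as $s\to\infty$, uniformly over instances.

Let $\mathcal L=\sum_v\ell_v(\mathrm{Id}-P_v)$. Then $-\mathcal L$ generates the chain in which each legal recoloring has rate $1$. This chain is irreducible because $|L_v|\ge d_v+2$. For large $s$, we prove by induction on $|V|$ that its spectral gap is at least $\theta s/2$. Since $\ell_v\le Ks$, the instance then has gap $\gamma$.

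The claim is immediate for one vertex. For the inductive step, the induction hypothesis and Theorem 2 show that **every smaller instance in the class satisfies $\mathrm{AT}(C_1)$**. Let $\mathcal Lf=\kappa f$ with $f\ne0$ and $0<\kappa\le s$. It suffices to prove $\kappa\ge(\theta-o(1))s$.

### Notation

Let $\chi_{v,c}=\mathbf 1[c\in L_v\setminus\sigma(N[v])]$ indicate that the move $(v,c)$ is legal. Put
$$\partial_{v,c}F(\sigma)=\chi_{v,c}\big(F(\sigma^{v\to c})-F(\sigma)\big),\qquad\xi_v=f-P_vf.$$
For every $F$,
$$\mathbb E\operatorname{Var}_vF\le\frac1{2s}\sum_c\mathbb E(\partial_{v,c}F)^2.\tag{17}$$
For families of random variables $g=(g_{v,c})$, define
$$\|g\|^2=\sum_{v,c}\mathbb Eg_{v,c}^2,\qquad\mathcal X(g,g')=\sum_c\sum_{u\sim v}\mathbb E[g_{u,c}g'_{v,c}],\qquad Q(g)=\sum_{v,c}\mathbb E[\ell_vg_{v,c}^2]+\mathcal X(g,g).$$
The symmetric forms $\mathcal X$ and $Q$ have norms at most $Ks$ and $2Ks$, respectively. Finally set
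$$\mathcal D=\|\partial f\|^2=2\sum_v\mathbb E[\ell_v\xi_v^2]=2\langle f,\mathcal Lf\rangle>0.$$
In particular, $\sum_v\mathbb E\xi_v^2\le\mathcal D/(2s)$.

### Step 1. Second differences

Two legal moves $(u,a),(v,c)$ with $u\ne v$ are *compatible* unless $u\sim v$ and $a=c$. Compatible moves span a rectangle of four proper colorings. For them, put
$$\square_{u,a,v,c}=f(\sigma^{u\to a,v\to c})-f(\sigma^{u\to a})-f(\sigma^{v\to c})+f(\sigma),$$
and put $\square_{u,a,v,c}=0$ in all other cases. Let $R=\sum_{u\ne v}\sum_{a,c}\mathbb E\,\square_{u,a,v,c}^2$.

At each corner of a rectangle, multiply the two outgoing increments of $f$. The four products sum to $\square^2$. This is the four-corner identity used in [Haq, Yan]. Expanding the square of $\mathcal Lf=-\sum_{v,c}\partial_{v,c}f$ therefore gives
$$\frac{\kappa\mathcal D}2=\mathbb E(\mathcal Lf)^2=\sum_v\mathbb E[\ell_v^2\xi_v^2]+\mathcal X(\partial f,\partial f)+\frac R4.\tag{18}$$
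As $\kappa\le s$, it follows that $R=O(s\mathcal D)$.

We next show that
$$Y:=\sum_{u\ne v}\sum_c\mathbb E(\partial_{v,c}\xi_u)^2=O(\mathcal D).\tag{19}$$
Let $\sigma'=\sigma^{v\to c}$ be a legal move, and compare $\ell_u\xi_u=-\sum_a\partial_{u,a}f$ at $\sigma$ and $\sigma'$. If $u\not\sim v$, the legal moves at $u$ are the same in both colorings. If $u\sim v$, they can differ only by $(u,c)$ at $\sigma$ and $(u,\sigma_v)$ at $\sigma'$, and $\ell_u$ changes by at most one. Thus
$$s\,|\partial_{v,c}\xi_u|\le\sum_a|\square_{u,a,v,c}|+\mathbf 1[u\sim v]\Big(|\partial_{u,c}f(\sigma)|+|\partial_{u,\sigma_v}f(\sigma')|+|\xi_u(\sigma)|\Big).$$
Square and sum over $u$ and the legal moves. Reversing the move shows that the two middle terms have the same total. Hence
$$s^2Y\le4\Big(KsR+2Ks\mathcal D+K^2s^2\sum_u\mathbb E\xi_u^2\Big)=O(s^2\mathcal D),$$
which is (19).

### Step 2. Centering the gradient

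Define
$$m_{v,c}=\partial_{v,c}f+\chi_{v,c}\xi_v=\chi_{v,c}\,\xi_v(\sigma^{v\to c}).$$
Then
$$P_v\sum_cm_{v,c}^2=(\ell_v-1)P_v\xi_v^2,\qquad\text{so}\qquad\|m\|^2=(1-o(1))\frac{\mathcal D}2.\tag{20}$$
Let $R^{=}=\sum_c\sum_{u\ne v,\,u\not\sim v}\mathbb E\,\square_{u,c,v,c}^2$. We claim that
$$Q(m)+R^{=}\le\frac{\kappa\mathcal D}2+O(\sqrt s\,\mathcal D).\tag{21}$$
We compare with the three terms of (18).

*The diagonal term.* By (20), $\sum_{v,c}\mathbb E[\ell_vm_{v,c}^2]\le\sum_v\mathbb E[\ell_v^2\xi_v^2]$.

*The edge term.* Put $b=m+\partial f$. Then
$$\mathcal X(m,m)-\mathcal X(\partial f,\partial f)=\sum_c\sum_{u\sim v}\mathbb E[b_{u,c}\chi_{v,c}\xi_v].$$
For $u\sim v$, the variable $b_{u,c}$ vanishes when $\sigma_v=c$. So we may replace $\chi_{v,c}$ by $\mathbf 1[c\in A_v]$, which does not depend on $\sigma_v$. Since $P_v\xi_v=0$, Cauchy–Schwarz bounds the sum in absolute value by
$$\Big(\sum_c\sum_{u\sim v}\mathbb E\operatorname{Var}_vb_{u,c}\Big)^{1/2}\Big(K^2s^2\sum_v\mathbb E\xi_v^2\Big)^{1/2}.$$
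A legal move $(v,a)$ with $c\notin\{\sigma_v,a\}$ changes $b_{u,c}$ by $2\square_{u,c,v,a}+\chi_{u,c}\partial_{v,a}\xi_u$. The moves of $v$ into and out of color $c$ together contribute at most $2\mathbb Eb_{u,c}^2$ to $\sum_a\mathbb E(\partial_{v,a}b_{u,c})^2$. By (17),
$$\sum_c\sum_{u\sim v}\mathbb E\operatorname{Var}_vb_{u,c}\le\frac{8R+2KsY+2Ks\|b\|^2}{2s}=O(\mathcal D).$$
So the edge terms differ by $O(\sqrt s\,\mathcal D)$.

*The second differences.* Fix distinct nonadjacent $u,v$ and all other colors. Then $f$ is a matrix indexed by $A_u\times A_v$. Subtract a function of the row and a function of the column to obtain a matrix $F$ with zero row and column sums. This does not change second differences. For fixed $(a,c)\in A_u\times A_v$, the four terms of $\square_{u,a,v,c}$ are now orthogonal. Its mean square is therefore
$$F(a,c)^2+\frac1{\ell_v}\sum_{c'}F(a,c')^2+\frac1{\ell_u}\sum_{a'}F(a',c)^2+\frac{\Sigma}{\ell_u\ell_v},\qquad\Sigma=\sum_{a',c'}F(a',c')^2.$$
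The sum over all $(a,c)$ is $4\Sigma$, and the sum over $a=c$ is at most $(1+3/s)\Sigma$. Hence $R^{=}\le(1+3/s)R/4=R/4+O(\mathcal D)$. This proves (21).

### Step 3. Vertices with too few available colors

Call $v$ *bad* in $\sigma$ if $\ell_v(\sigma)<\bar\ell_v-s^{3/4}$. We claim that
$$\sum_{v,c}\mathbb E[m_{v,c}^2;\ v\text{ bad}]=o(1)\,\mathcal D.\tag{22}$$

The instance $G-v$ satisfies $\mathrm{AT}(C_1)$. The function $\ell_v$ depends on at most $Ks$ colors, and changing one of them changes it by at most one. We follow the entropy proof of the bounded differences inequality [BLM, Section 6.1]. For real $x$, we have $\operatorname{Ent}_u\mathrm e^{x\ell_v}\le\frac{x^2}8P_u\mathrm e^{x\ell_v}$, and so
$$\operatorname{Ent}\mathrm e^{x\ell_v}\le\frac{C_1Ks\,x^2}8\,\mathbb E\,\mathrm e^{x\ell_v}\qquad\text{in }G-v.$$
By Herbst's argument, $v$ is bad with probability at most $\exp(-2\sqrt s/(C_1K))$ in $G-v$.

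Pinning $\sigma_v=a$ conditions this measure on $a\in A_v$, an event of probability at least $\mathrm e^{-5K}$ by (1). So for large $s$,
$$\mu(v\text{ bad}\mid\sigma_v)\le\mathrm e^{-t},\qquad t=\frac{\sqrt s}{C_1K}.$$
Apply the entropy inequality $\mathbb E[FZ]\le\operatorname{Ent}F+\mathbb EF\log\mathbb E\mathrm e^Z$ conditionally on $\sigma_v$, with $F=\xi_v^2$ and $Z=t\,\mathbf 1[v\text{ bad}]$. It gives
$$t\,\mathbb E[\xi_v^2;\ v\text{ bad}]\le\mathbb E\operatorname{Ent}(\xi_v^2\mid\sigma_v)+\mathbb E\xi_v^2.$$

The instance pinned at $\sigma_v$ also satisfies $\mathrm{AT}(C_1)$. The uniform law on $\ell$ points satisfies the standard log-Sobolev inequality $\operatorname{Ent}F^2\le(2+\log\ell)\operatorname{Var}F$. Together with (17) and (19), these give
$$\sum_v\mathbb E\operatorname{Ent}(\xi_v^2\mid\sigma_v)\le C_1\big(2+\log(Ks)\big)\frac Y{2s}=O\Big(\frac{\log s}s\Big)\mathcal D.$$
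Badness of $v$ does not depend on $\sigma_v$. So by (20), the left side of (22) is at most
$$Ks\sum_v\mathbb E[\xi_v^2;\ v\text{ bad}]=O(s^{-1/2}\log s)\,\mathcal D.$$

### Step 4. Hidden hard-core models

Fix a color $c$. Following [Yan], draw $\sigma\sim\mu$ and let $I=\sigma^{-1}(c)$. Recolor each $v\in I$ independently and uniformly from $A_v(\sigma)\setminus\{c\}$. The result $\eta$ is a proper coloring that does not use $c$, and $(\eta,I)$ determines $\sigma$.

Since $I$ is independent, $A_v(\sigma)=A_v(\eta)$ for $v\in I$. Hence, given $\eta$, the set $I$ is hard-core on $\{v:c\in L_v\}$ with activities
$$\lambda_v=\frac1{\ell_v(\eta)-1}\le\frac1{s-1}.$$

Let $W$ be the set of vertices with $c\in L_v$ that are not bad in $\eta$. Condition on $\eta$ and on $I\setminus W$. Then $I\cap W$ has a hard-core law $\nu$ on the subgraph induced by $W'=W\setminus N(I\setminus W)$. Its activities satisfy $\lambda_v\le\lambda_v^*$. By Lemma 8, both Lemma 6 and Corollary 7 apply to it.

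If $\chi_{v,c}(\sigma)=1$, then $\sigma$ and $\eta$ agree on $N[v]$. So $v$ is a free vertex of this model exactly when $\chi_{v,c}(\sigma)=1$ and $v$ is not bad in $\sigma$. In that case $1+1/\lambda_v=\ell_v(\sigma)$.

For $v\in W'$, let $\psi_v=\mathbb E_\nu[\xi_v(\sigma)\mid v\text{ free}]$. Conditioning on $v$ being free gives the hard-core model on $W'\setminus N[v]$. Lemma 6 for that model yields
$$\mathbb E_\nu\big[(\xi_v-\psi_v)^2;\ v\text{ free}\big]\le\frac1{\theta(s-1)}\sum_{u:\,u\ne v}\mathbb E_\nu(\partial_{u,c}\xi_v)^2.\tag{23}$$

Now consider the following function of $I\cap W$:
$$h=f(\sigma)+\sum_{v\in I\cap W}\psi_v.$$
The added term is linear, so $\partial_u\partial_vh=\square_{u,c,v,c}$ for distinct nonadjacent free $u,v$. Put $g_{v,c}=\partial_vh$ for $v\in W'$, and $g_{v,c}=0$ otherwise. Then
$$g_{v,c}=\mathbf 1[v\text{ not bad in }\sigma]\,m_{v,c}-\mathbf 1[v\text{ free}]\,(\xi_v-\psi_v).$$

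Carry out this construction for every $c$, using the same $\sigma$. By (22), (23) and (19),
$$\|g-m\|^2\le o(1)\,\mathcal D+\frac{2Y}{\theta(s-1)}=o(1)\,\mathcal D.$$
Consequently $\|g\|^2=(1+o(1))\mathcal D/2$, and
$$|Q(g)-Q(m)|\le2Ks\,\|g-m\|\,\|g+m\|=o(1)\,s\mathcal D.$$

Apply Corollary 7 to $h$, average over the conditioning, and sum over $c$. With (21), this gives
$$\theta(s-1)\|g\|^2\le Q(g)+R^{=}\le\frac{\kappa\mathcal D}2+o(1)\,s\mathcal D.$$
Therefore $\kappa\ge(\theta-o(1))s$. No error term depends on $|V|$, so a single $s_0(K)$ ensures $\kappa\ge\theta s/2$ at every stage of the induction. ∎

## 7. Mixing and the distributed algorithm: proof of Theorem 1

Put $s=q-\Delta$. Take $K=5$ in case (a) and $K=1+1/\delta$ in case (b). Then $q\le Ks$, so the lists $L_v=[q]$ form an $(s,K)$-instance. Theorem 3 applies to it and to all its pinnings. By Theorem 2, it satisfies $\mathrm{AT}(C_1)$, where $C_1$ depends only on $K$.

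### Mixing

By convexity of entropy,
$$\operatorname{Ent}\Big(\frac1n\sum_vP_vf\Big)\le\operatorname{Ent}f-\frac1n\sum_v\mathbb E\operatorname{Ent}_vf\le\Big(1-\frac1{C_1n}\Big)\operatorname{Ent}f.$$
The relative entropy of a point mass is at most $n\log q$. For $q\le5n$, Pinsker's inequality now gives part 2. For $q>5n$, part 2 follows from the classical coupling argument [Jer].

For part 1 we use the continuous-time Metropolis chain. Each vertex, at rate $1$, proposes a uniform color in $[q]$ and accepts it if no neighbor has that color. On proper colorings its generator is $-\mathcal L/q$. We have $\ell_v/q\ge1/K$, and Jensen's inequality gives $\operatorname{Cov}_v(f,\log f)\ge\operatorname{Ent}_vf$. So the density $f_t$ of the chain satisfies
$$\frac d{dt}\operatorname{Ent}f_t=-\sum_v\mathbb E\Big[\frac{\ell_v}q\operatorname{Cov}_v(f_t,\log f_t)\Big]\le-\frac{\operatorname{Ent}f_t}{KC_1}.$$
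From any proper coloring, the chain is thus within $\varepsilon/4$ of uniform after time $O(\log(n/\varepsilon))$ when $q\le5n$. When $q>5n$ the same holds, because using identical proposals in two copies contracts their expected Hamming distance at rate at least $1/5$.

Start with every vertex colored $1$. Each proposal is accepted with conditional probability at least $1/K$. A vertex that has accepted a proposal never again conflicts with a neighbor. So the coloring is proper by time $K\log(4n/\varepsilon)$, except with probability $\varepsilon/4$. Hence the law of the chain is within $\varepsilon/2$ of uniform at a time $T=O(\log(n/\varepsilon))$.

### Simulation

We simulate the chain by resolving updates in advance, a method of Feng, Hayes and Yin [FHY21]. We include the proof to track $\varepsilon$.

Each vertex generates its updates $(t,c)$, consisting of a time in $[0,T]$ and a proposed color, and sends them to its neighbors. In each subsequent round, every vertex $v$ examines its earliest undecided update $(t,c)$. For a neighbor $u$, its *candidates* are

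* the color of $u$ after its last decided update before time $t$, or its initial color if there is none, and
* the colors proposed by the undecided updates of $u$ before time $t$.

The true color of $u$ at time $t$ is a candidate. Say that $u$ *blocks* the update if its candidates include both $c$ and another color. If no neighbor blocks, then $v$ knows whether the update is accepted, and announces the decision.

The globally earliest undecided update is never blocked. So every update is eventually decided, and all decisions agree with the chain.

Suppose that the update $(t,c)$ of $v$ is decided in round $j\ge2$. One possibility is that the preceding update of $v$ was decided in round $j-1$. Otherwise, some neighbor $u$ blocked it in round $j-1$, and in that round $u$ decided an update $(t',c')$ with $t'<t$. Let $b$ be the color of $u$ just before time $t'$. The decision replaces the two candidates $b,c'$ by one of them. If both differed from $c$, then $u$ would still block. Hence $c\in\{b,c'\}$.

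An update decided in round $j$ therefore ends a sequence of $j$ updates with increasing times, of the following form. Each update after the first is either at the same vertex as its predecessor, or is at a neighboring vertex and proposes one of at most two colors determined by the past.

Along a fixed sequence of $j$ vertices, the expected number of time-increasing sequences of updates is $T^j/j!$. Given all update times and all earlier proposals, each step to a neighbor meets its color condition with probability at most $2/q$. So the expected number of such sequences is at most
$$n\Big(1+\frac{2\Delta}q\Big)^{j-1}\frac{T^j}{j!}\le n\Big(\frac{3\mathrm eT}j\Big)^j.$$
This is at most $\varepsilon/4$ for $j=\lceil6\mathrm eT+\log_2(4n/\varepsilon)\rceil$. If no such sequence exists, then every vertex has fewer than $j$ updates, and all updates are decided within $j$ rounds.

The algorithm spends $j$ rounds sending the updates, one per round, and $j$ rounds deciding them. It uses only the order of the times. Round them to multiples of $\varepsilon/(4n^2T)$. The rounded times are distinct except with probability $\varepsilon/4$, and each message has $O(\log(nq/\varepsilon))$ bits.

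After $2j=O(\log(n/\varepsilon))$ rounds, every vertex outputs its current color. The output equals the state of the chain at time $T$ except with probability $\varepsilon/2$. Its law is therefore within $\varepsilon$ of uniform. ∎
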